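\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Ww}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\sG}{\mathsf G}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Win}{W_{\mathrm{in}}}
\newcommand{\Wout}{W_{\mathrm{out}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
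\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\begin{document}

\title[Correlations of double-dimer loops]{Correlations of double-dimer loops: the imaginary DOZZ formula and tau functions with general monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{dimer model, loop models, imaginary DOZZ formula, isomonodromic tau function, Fisher--Hartwig asymptotics}

\begin{abstract}
We study the double-dimer model on the full-plane lattice $\delta\ZZ^2$. Mark three faces, and change the weight of the loops separating the $j$-th face from the other two from $2$ to any $n_j\in\CC\smallsetminus(-\infty,-2]$. We find the asymptotics of the resulting correlation function as $\delta\to0$, with all constants. Its structure constant is the imaginary DOZZ formula at central charge one, which proves the prediction of Ikhlef, Jacobsen and Saleur for this lattice model. For any number of faces, we prove that Kenyon's $\SL(2,\CC)$ loop observables converge, after an explicit renormalization, to a product of two isomonodromic tau functions. The local monodromies need not be unipotent or commute.
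\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two independent uniform dimer covers of the square lattice, drawn together, form a collection of disjoint loops and doubled edges. This \emph{double-dimer model} is a loop model with loop weight $2$. Kenyon~\cite{KenyonDD} showed that the expected product of the half-traces of an $\SL(2,\CC)$ connection along the loops is a determinant. Dub\'edat~\cite{DubedatDD} identified its scaling limit in the half-plane with an isomonodromic tau function, and with an observable of the conformal loop ensemble $\mathrm{CLE}_4$, when the monodromy around each puncture is unipotent. Convergence of the homotopy classes of the loops followed~\cite{BasokChelkak,BaiWan}, and convergence of the loops as curves was obtained recently~\cite{OpenAI,Li}.

These results concern macroscopic loops. Indeed, unipotency is the condition which makes the small loops around a puncture invisible. The correlation functions in the conformal field theory of loop models are different: they change the weight of \emph{every} loop around a marked point, down to the lattice scale. Extending a conjecture of Delfino and Viti~\cite{DV}, Ikhlef, Jacobsen and Saleur~\cite{IJS} predicted that in critical lattice loop models the three-point functions of this kind are given by the structure constants of Liouville theory with central charge $c\le 1$. These are known as the \emph{imaginary DOZZ formula}~\cite{Schomerus,Zamolodchikov,KP}. Ang, Cai, Sun and Wu~\cite{ACSW} proved the continuum counterpart for CLE by means of Liouville quantum gravity; see~\cite{NRJ,ACJ,Bootstrap} for further predictions and continuum results. The lattice statement does not follow from convergence to CLE, since the observable involves all scales and its weights may be negative or complex.

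Our first result is the lattice statement for the double-dimer model on $\delta\ZZ^2$. Throughout, a marked point is replaced on the lattice by the center of a face containing it. Let $\sG$ be the Barnes function, and put
\begin{gather}
g(u)=\sG(1+u)\sG(1-u),\qquad a_\delta(\theta)=g(\theta)^2\,(\delta/\sqrt2)^{2\theta^2},\notag\\
\sC(\theta_1,\theta_2,\theta_3)=\frac{g(\theta_1+\theta_2+\theta_3)\,g(\theta_1+\theta_2-\theta_3)\,g(\theta_1-\theta_2+\theta_3)\,g(\theta_1-\theta_2-\theta_3)}{g(2\theta_1)\,g(2\theta_2)\,g(2\theta_3)}.\label{eq:DOZZ}
\end{gather}
The function $\sC$ is the imaginary DOZZ formula at $c=1$, normalized by $\sC(\theta,0,\theta)=1$.

\begin{thma}\label{thm:1}
Let $x_1,x_2,x_3\in\CC$ be distinct, and let $N_{\delta,j}$ be the number of double-dimer loops in $\delta\ZZ^2$ which separate $x_j$ from the other two points. If $|\Re\theta_j|<\frac12$ for $j=1,2,3$, then
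\[
\lim_{\delta\to0}\frac{\EE\prod_{j=1}^3(\cos2\pi\theta_j)^{N_{\delta,j}}}{a_\delta(\theta_1)a_\delta(\theta_2)a_\delta(\theta_3)}
=\sC(\theta_1,\theta_2,\theta_3)\prod_{i<j}|x_i-x_j|^{2(\theta_k^2-\theta_i^2-\theta_j^2)},
\]
where $\{i,j,k\}=\{1,2,3\}$. The convergence is locally uniform in all the variables.
\end{thma}

The new loop weights $n_j=2\cos2\pi\theta_j$ range over $\CC\smallsetminus(-\infty,-2]$. Two probabilistic consequences are derived in Corollary~\ref{cor:prob}. The normalized probability that no loop separates any two of three given points tends to $2^{-1/4}$, and the covariance of $N_{\delta,1}$ and $N_{\delta,2}$ tends to $-3\zeta(3)/\pi^4$ wherever the points are.

Our second result treats any number $n\geq 2$ of distinct points $\bx=(x_1,\dots,x_n)$. Call a matrix in $\SL(2,\CC)$ \emph{admissible} if its trace is not in $(-\infty,-2]$. Call a representation $\rho:\pi_1(\widehat\CC\smallsetminus\bx)\to\SL(2,\CC)$, or the flat bundle $E$ with holonomy $\rho$, admissible if the holonomy around each $x_j$ is admissible. In a flat frame near $x_j$, the counterclockwise holonomy is then $e^{-2\pi i\Theta_j}$ for a unique traceless matrix $\Theta_j$ with eigenvalues $\pm\theta_j$, $|\Re\theta_j|<\frac12$. Define
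\[
Z_\delta(E)=\EE\prod_{\text{loops }\ell}\frac{\Tr\rho(\ell)}2,\qquad F_\delta(E)=F_\delta(\bx;\rho)=\frac{Z_\delta(E)}{\prod_{j}a_\delta(\theta_j)}.
\]

A \emph{Fuchsian frame} of $E$ is a holomorphic frame $\Psi$ over $\widehat\CC\smallsetminus\bx$, of determinant one, whose matrix in a flat frame near each $x_j$ is
\begin{equation}\label{eq:frame}
\Psi(z)=(z-x_j)^{\Theta_j}\Phi_j(z),\qquad \Phi_j\text{ holomorphic at }x_j.
\end{equation}
An \emph{anti-Fuchsian frame} $\wt\Psi$ is an antiholomorphic frame defined in the same way, with the factor $(\bar z-\bar x_j)^{-\Theta_j}$. By Liouville's theorem, such frames are unique up to a constant right factor, and they solve Fuchsian systems
\[
\Psi^{-1}\partial\Psi=\sum_j\frac{A_j}{z-x_j},\qquad \wt\Psi^{-1}\bar\partial\wt\Psi=\sum_j\frac{\wt A_j}{\bar z-\bar x_j},\qquad \sum_jA_j=\sum_j\wt A_j=0.
\]

\begin{thma}\label{thm:2}
The limit $F=\lim_{\delta\to0}F_\delta$ exists locally uniformly in $\bx$ and in admissible $\rho$. It has the following properties.
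\begin{enumerate}
\item $F$ is holomorphic in $\rho$, and $F(\bx;\rho)=F(\phi(\bx);\phi_*\rho)\prod_j|\phi'(x_j)|^{2\theta_j^2}$ for M\"obius maps $\phi$.
\item Wherever $F\neq0$, the frames $\Psi$ and $\wt\Psi$ exist, and
\begin{equation}\label{eq:JMU}
\frac{\partial\log F}{\partial x_j}=H_j:=\sum_{k\ne j}\frac{\Tr A_jA_k}{x_j-x_k},\qquad
\frac{\partial\log F}{\partial\bar x_j}=\wt H_j:=\sum_{k\ne j}\frac{\Tr\wt A_j\wt A_k}{\bar x_j-\bar x_k}.
\end{equation}
\item Let $n\ge3$, and let $x_2\to x_1$ along a ray, with $\rho$ fixed. Suppose that the holonomy around the pair $x_1,x_2$ has trace $2\cos2\pi\sigma$, $|\Re\sigma|<\frac12$, and let $E'$ be the bundle in which this pair is merged at $x_1$. If $\sC(\theta_1,\theta_2,\sigma)F(E')\ne0$, then
\[
F(\bx;\rho)\sim\sC(\theta_1,\theta_2,\sigma)\,|x_1-x_2|^{2(\sigma^2-\theta_1^2-\theta_2^2)}F(E').
\]
\end{enumerate}
\end{thma}

The tau function of Jimbo, Miwa and Ueno~\cite{JMU} is defined, up to a constant factor, by $d\log\tau=\sum_jH_j\,dx_j$. Thus \eqref{eq:JMU} says that, away from its zeros, $F$ is locally a product $\tau(\bx)\wt\tau(\bar\bx)$ of two tau functions, and the third part supplies a normalization. For $n=4$ these are Painlev\'e~VI tau functions, whose expansion in $c=1$ conformal blocks was found in~\cite{GIL}.

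The closest earlier lattice results with non-unipotent monodromy concern diagonal $\rho$. In that case $Z_\delta$ is a Fourier transform of the height function, which was studied by Pinson~\cite{Pinson} and Dub\'edat~\cite{DubedatCR}. Basok and Izyurov~\cite{BI} differentiated this determinant in the monodromy parameter to prove a central limit theorem for the number of loops around one point. In Theorem~\ref{thm:1}, diagonal representations reach only the triples with $\theta_1\pm\theta_2\pm\theta_3\in\ZZ$, where $\sC$ equals $1$ or $0$.

We now describe the proof, which makes no use of CLE. For two punctures on a lattice diagonal, $Z_\delta$ is a product of Toeplitz determinants. The underlying Toeplitz matrix is a Hermitian contraction, and this bounds the inverse Kasteleyn operator by the inverse square root of the distance to a puncture. Such a crude bound already identifies the scaling limit of the inverse when $|\Re\theta|<\frac12$, so no fine analysis near the punctures is needed. We then prove an exact formula for the effect of exchanging the parts of two bundles inside a contour. It involves the inverse operators only near the contour. Any configuration, together with its mirror image, is built from diagonal pairs by such exchanges. This step is a two-dimensional analogue of Basor's localization theorem~\cite{Basor}. The limit of the exchange formula is a product of two Widom constants~\cite{Widom}, whose relation to tau functions is known from~\cite{CGL}; see also~\cite{Palmer}.

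To compute the three-point constant, we differentiate in the monodromy. We add a fourth puncture with infinitesimal monodromy and carry it from $x_1$ to $x_2$. This expresses a logarithmic derivative of the constant as a hypergeometric integral. Dependence on monodromy was used to find connection constants of tau functions in~\cite{ILP}.

We work only with the full-plane square lattice. We do not treat the excluded ray of weights, where two Fisher--Hartwig terms of equal order compete already for two punctures, see~\cite{DIK}.

\subsection*{Organization of the paper}
Section~\ref{sec:K} introduces the twisted Kasteleyn operator, derives the asymptotics of its inverse from an a priori bound, and treats two punctures. Section~\ref{sec:surgery} contains the exchange formula and the convergence of $F_\delta$. In Section~\ref{sec:tau} we identify the limit and prove both theorems.

\section{Kasteleyn operator with monodromy and its inverse}\label{sec:K}

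\subsection{Loop observables as determinants}
We color $\delta\ZZ^2$ as a checkerboard and write $b$ and $w$ for black and white vertices. The dimer measure is the Gibbs measure of maximal entropy, which is invariant under all symmetries of the lattice. Put $K(w,b)=(b-w)/\delta$ for adjacent vertices, and $\epsilon_u=(-1)^{\Im u/\delta}$. The inverse of $K$ is
\[
G(b,w)=\int_{[-\pi,\pi]^2}\frac{e^{i\langle\xi,b-w\rangle/\delta}}{2i\sin\xi_1-2\sin\xi_2}\,\frac{d\xi}{4\pi^2},
\]
and by~\cite{KenyonDomino} it satisfies
\begin{equation}\label{eq:G}
G(b,w)=\frac\delta{2\pi}\Big(\frac1{b-w}+\frac{\epsilon_b\epsilon_w}{\bar b-\bar w}\Big)+O\Big(\frac{\delta^2}{|b-w|^2}\Big).
\end{equation}

A function on black vertices is \emph{discrete holomorphic} if $Kf=0$, and a function on white vertices if $fK=0$. Such a function is discrete harmonic on each of the sublattices $\epsilon=\pm1$. We use two standard consequences, see e.g.~\cite{ChS}.
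\begin{itemize}
\item[(H1)] If $f$ is discrete holomorphic in a disc centered at a vertex $u$, then $|f(u)|$ is at most an absolute constant times the average of $|f|$ over the disc.
\item[(H2)] A locally bounded sequence of discrete holomorphic functions with $\delta\to0$ has a subsequence along which $f_\delta(u)=f^+(u)+\epsilon_uf^-(u)+o(1)$ locally uniformly, with $f^+$ holomorphic and $f^-$ antiholomorphic.
\end{itemize}

Let $E$ be a flat $\SL(2,\CC)$ bundle on the sphere punctured at finitely many face centers. Let $K_E(w,b)$ be $K(w,b)$ times the parallel transport from $b$ to $w$. Choose unimodular frames at the vertices which are flat near infinity. Then $V=K_E-K$ has finitely many nonzero entries; here and below a scalar kernel is tensored with the $2\times2$ identity matrix. Kenyon's formula reads
\begin{equation}\label{eq:Kenyon}
Z_\delta(E)=\det(1+GV).
\end{equation}
It is proved in~\cite{KenyonDD} for finite graphs. To obtain \eqref{eq:Kenyon}, exhaust the lattice by Temperleyan squares. The inverse Kasteleyn matrices and the dimer measures converge~\cite{KenyonDomino}. The product of half-traces depends only on the loops which meet the support of $V$, so it is bounded. It is almost surely continuous in the local topology, because the superposition has no infinite path~\cite[Theorem~4.8]{KOS}. Hence both sides converge.

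If $Z_\delta(E)\ne0$, then
\begin{equation}\label{eq:GE}
G_E=G-GV(1+GV)^{-1}G
\end{equation}
is a two-sided inverse of $K_E$. It is the only right inverse which tends to zero as $b\to\infty$, since a decaying solution of $K_Ef=0$ satisfies $(1+GV)f=0$. In particular, it does not depend on the frames. By Cramer's rule, $Z_\delta(E)G_E(b,w)$ is a polynomial in the entries of $V$. If $E'$ is another bundle, then
\begin{equation}\label{eq:resolvent}
Z_\delta(E')=Z_\delta(E)\det\big(1+G_E(K_{E'}-K_E)\big),\qquad G_E-G_{E'}=G_E(K_{E'}-K_E)G_{E'},
\end{equation}
the second identity assuming $Z_\delta(E')\ne0$. All lattice determinants in this paper are determinants of finite-rank perturbations of the identity.

\subsection{An a priori bound and the asymptotics of the inverse}
We present a bundle by finitely many polygonal cuts, a flat frame on their complement, and transition matrices across them. A \emph{family} is a sequence of bundles $E_\delta$, $\delta\to0$, punctured at face centers, whose punctures, cuts and transition matrices converge to those of an admissible bundle $E$ with distinct punctures. Norms are taken in these frames. Passing to another system of cuts, or to a flat frame on a disc without punctures, changes norms by bounded factors. We write $\lesssim$ for inequalities up to a constant independent of $\delta$ and of the vertices.

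For $L\subset\CC$, put
\[
\omega_L(u)=(\delta+\dist(u,L))^{-1/2}(1+|u|)^{-1/2},\qquad\omega_\varnothing=0.
\]

\begin{defin}
A family is \emph{tame} if, for all small $\delta$, we have $Z_\delta(E_\delta)\ne0$ and
\begin{equation}\label{eq:tame}
|G_{E_\delta}(b,w)|\lesssim\frac{\delta}{|b-w|}+\delta\,\omega_L(b)\,\omega_L(w)\qquad\text{for all }b,w,
\end{equation}
where $L=L_\delta$ is a union of a bounded number of segments or points in a fixed bounded region.
\end{defin}

\begin{lemma}\label{lem:tame}
Let $E_\delta\to E$ be a tame family with punctures $\bx_\delta\to\bx$. Let $U\subset\CC\smallsetminus\bx$ be compact, and fix $0<r<\min(1,\dist(U,\bx)/20)$.
\begin{enumerate}
\item If $b\in U$ or $w\in U$, then \eqref{eq:tame} holds with $L=\bx_\delta$. If moreover $|b-w|\le4r$, then $G_{E_\delta}(b,w)-G(b,w)=O(\delta)$ in a local flat frame.
\item The bundle $E$ has a Fuchsian frame $\Psi$ and an anti-Fuchsian frame $\wt\Psi$. Uniformly in $b,w\in U$ with $|b-w|\ge r$,
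\begin{equation}\label{eq:asymp}
G_{E_\delta}(b,w)=\frac\delta{2\pi}\Big(\frac{\Psi(b)\Psi(w)^{-1}}{b-w}+\epsilon_b\epsilon_w\frac{\wt\Psi(b)\wt\Psi(w)^{-1}}{\bar b-\bar w}\Big)+o(\delta).
\end{equation}
For $|b-w|\le r$, the same formula holds for $G_{E_\delta}-G$ in a local flat frame, with the identity matrix subtracted from both numerators.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $w\in U$; the other case is symmetric. The average of $\omega_L$ over a disc of radius $r'\le1$ centered at a vertex $u$ is $\lesssim(r')^{-1/2}(1+|u|)^{-1}$.

If $|b-w|\le4r$, use a flat frame on $B(w,10r)$. There $G_{E_\delta}-G$ is discrete holomorphic in both variables, also across the diagonal. By \eqref{eq:tame}, the average of its norm over $B(b,r)\times B(w,r)$ is $O(\delta)$. Applying (H1) in each variable gives the claim.

If $|b-w|>4r$, apply (H1) to $G_{E_\delta}$ on $B(b,r')\times B(w,r)$, where $r'=\min(r,\dist(b,\bx_\delta)/2)$, using a flat frame on each disc. This gives the bound $\delta|b-w|^{-1}+\delta(r')^{-1/2}(1+|b|)^{-1}$, as required.

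(2) Let $w_\delta\to w\in U$ be white vertices. By (1) and (H2), along a subsequence on which $\epsilon_{w_\delta}$ is constant,
\[
2\pi\delta^{-1}G_{E_\delta}(b,w_\delta)=f^+(b)+\epsilon_b\epsilon_{w_\delta}f^-(b)+o(1)
\]
locally uniformly away from $\bx$ and $w$. We may also apply (H2) to $\delta^{-1}(G_{E_\delta}-G)(\cdot,w_\delta)$ near $w$. Together with \eqref{eq:G}, this shows that $f^+(z)-(z-w)^{-1}$ is holomorphic at $w$.

Hence $\Psi(z)=(z-w)f^+(z)$ consists of two holomorphic sections of $E$ and equals the identity at $w$. By (1), it is bounded at infinity and is $O(|z-x_j|^{-1/2})$ near $x_j$. The function $(z-x_j)^{-\Theta_j}\Psi(z)$ is single-valued near $x_j$. It is $o(|z-x_j|^{-1})$ because $|\Re\theta_j|<\frac12$, so its singularity is removable. Then $\det\Psi$ is holomorphic on the sphere and therefore equals one. Thus $\Psi$ is the Fuchsian frame normalized at $w$. The same argument applies to $f^-$.

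The subsequential limits are thereby identified. The convergence is uniform since the sequence $w_\delta$ was arbitrary.
\end{proof}

\subsection{Two punctures on a lattice diagonal}
Let $T_m$ be the $m\times m$ Toeplitz matrix whose symbol on $(-\pi,\pi)$ is the indicator of $(-\pi,0)$. The Fisher--Hartwig theorem for two jumps~\cite{Basor,Ehrhardt,DIK} states that, as $m\to\infty$,
\begin{equation}\label{eq:FH}
\det\big(1+(e^{2\pi i\theta}-1)T_m\big)=e^{\pi i\theta m}(2m)^{-2\theta^2}g(\theta)^2(1+o(1)),
\end{equation}
locally uniformly in the strip $|\Re\theta|<\frac12$.

\begin{lemma}\label{lem:dipole}
Consider a family with two punctures $x_\delta\to x$ and $y_\delta\to y$ such that $x_\delta-y_\delta$ is parallel to $1+i$ or $1-i$. This family is tame, and $F_\delta\to|x-y|^{-4\theta^2}$, where $\theta=\theta_1=\theta_2$.
\end{lemma}

\begin{proof}
A quarter turn about a vertex multiplies $K$ by $i$. Exchanging the colors replaces $K_E$ by minus the transpose of the operator for the dual bundle. Neither operation affects the statement. So we may assume that the segment $L=[x_\delta,y_\delta]$ passes through the black vertices $b_j=\delta j(1-i)$, $1\le j\le m$, where $m=|x_\delta-y_\delta|/(\sqrt2\delta)$.

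Take as the cut the zigzag dual path crossing the edges $(b_j,b_j+\delta)$ and $(b_j,b_j+i\delta)$. Let $K^+$ be the part of $K$ on all edges with $w-b\in\{\delta,i\delta\}$, and let $I=\{b_1,\dots,b_m\}$. Then $V=K^+1_I\otimes(M-1)$, where $M$ is the transition matrix.

The Fourier symbol of $K^+$ is $-e^{-i\xi_1}-ie^{-i\xi_2}$. With $\varphi=\xi_1-\xi_2$, the symbol of $GK^+$ is therefore
\[
\frac1{1-q\,e^{2i\xi_2}},\qquad q=\frac{e^{i\varphi}+i}{e^{-i\varphi}+i},\qquad|q|^2=\frac{1+\sin\varphi}{1-\sin\varphi}.
\]
Its average over $\xi_2$ is $1$ if $\sin\varphi<0$ and $0$ if $\sin\varphi>0$. Hence the restriction of $GK^+$ to $I\times I$ is $T_m$, and
\[
Z_\delta=\det\big(1+T_m\otimes(M-1)\big).
\]
Putting $M$ in triangular form and using \eqref{eq:FH} for both eigenvalues gives the limit of $F_\delta$.

The matrix $T_m$ is Hermitian with spectrum in $[0,1]$. Since $M$ has no eigenvalue in $(-\infty,0]$, the matrices $1+s(M-1)$, $s\in[0,1]$, are invertible. By the spectral theorem, $1+T_m\otimes(M-1)$ has an inverse which is bounded in $\ell^2$ uniformly in $\delta$. By \eqref{eq:G}, the $\ell^2(I)$ norms of $(GK^+)(b,\cdot)$ and $G(\cdot,w)$ are $\lesssim\sqrt\delta\,\omega_L(b)$ and $\lesssim\sqrt\delta\,\omega_L(w)$. Now \eqref{eq:GE} and the Cauchy--Schwarz inequality give \eqref{eq:tame}.
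\end{proof}

\section{Exchanging parts of bundles and existence of the scaling limit}\label{sec:surgery}

Fix counterclockwise Jordan polygons $\gamma$ and $\gamma'$ with horizontal and vertical sides, with $\gamma$ inside $\gamma'$. Let $\mathbb A$ be the closed annulus between them. Let $E^\alpha$ and $E^\beta$ be two bundles which have no punctures in a fixed neighborhood of $\mathbb A$ and are identified there. Denote by $E^{\alpha\beta}$ the bundle equal to $E^\alpha$ inside $\gamma'$ and to $E^\beta$ outside $\gamma$, and define $E^{\beta\alpha}$ symmetrically. When we apply this to families, the identification is assumed to converge as well.

We abbreviate $K_\alpha=K_{E^\alpha}$, $Z_\alpha=Z_\delta(E^\alpha)$, and so on. The frames of $E^\alpha$ and $E^\beta$ are chosen to agree near $\mathbb A$.

\subsection{An exact exchange formula}
On the lattice, move $\gamma$ and $\gamma'$ by $O(\delta)$ onto the dual graph. Let $\chi$ and $\chi'$ be the operators of multiplication by the indicators of their interiors, and set
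\[
D=K_\alpha\chi-\chi K_\alpha=K_\beta\chi-\chi K_\beta,\qquad D'=K_\alpha\chi'-\chi'K_\alpha,\qquad\Delta=G_\alpha-G_\beta.
\]
Thus $D$ and $D'$ are supported on the edges crossing $\gamma$ and $\gamma'$.

\begin{lemma}\label{lem:exact}
If $\delta$ is small and $Z_\alpha Z_\beta\ne0$, then
\begin{equation}\label{eq:exact}
\frac{Z_{\alpha\beta}Z_{\beta\alpha}}{Z_\alpha Z_\beta}=\det(1-G_\alpha D'\Delta D).
\end{equation}
Moreover, $\Pi=\chi G_\alpha+(1-\chi)G_\beta$ satisfies $K_{\alpha\beta}\Pi=1+D\Delta$.
\end{lemma}

\begin{proof}
Write $K_\alpha-K_\beta=\Win+\Wout$, with the two terms supported inside $\gamma$ and outside $\gamma'$. Then $K_{\beta\alpha}=K_\alpha-\Win$, $K_{\alpha\beta}=K_\beta+\Win$, and $\Delta=-G_\alpha(\Win+\Wout)G_\beta$. By \eqref{eq:resolvent}, the left-hand side of \eqref{eq:exact} equals
\begin{equation}\label{eq:step}
\det\big[(1-G_\alpha\Win)(1+G_\beta\Win)\big]=\det(1+G_\alpha\Wout G_\beta\Win)=\det(1+\Wout G_\beta\Win G_\alpha).
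\end{equation}
Expanding the commutators gives
\[
G_\beta DG_\alpha=\chi G_\alpha-G_\beta\chi+G_\beta\Win G_\alpha,\qquad
G_\alpha D'\Delta=\chi'\Delta+G_\alpha\Win G_\beta.
\]
The last determinant in \eqref{eq:step} involves only entries of $G_\beta\Win G_\alpha$ with both arguments outside $\gamma'$. By the first identity, these are also the entries of $G_\beta DG_\alpha$. So \eqref{eq:step} equals
\[
\det(1+\Wout G_\beta DG_\alpha)=\det(1+G_\alpha\Wout G_\beta D).
\]
By the second identity, $\chi'G_\alpha\Wout G_\beta=-\chi'G_\alpha D'\Delta$. Since $D=D\chi'$, this proves \eqref{eq:exact}.

The last claim follows from $K_{\alpha\beta}\chi=\chi K_\alpha+D$ and $K_{\alpha\beta}(1-\chi)=(1-\chi)K_\beta-D$.
\end{proof}

\subsection{Scaling limit of the exchange formula}
On $\CC^2$-valued functions holomorphic near $\mathbb A$, let
\[
(Pf)(u)=\frac1{2\pi i}\oint_{\gamma'}\frac{f(z)\,dz}{z-u}
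\]
be the projection onto the functions which extend holomorphically inside $\gamma$. Let $J$ be an $\SL(2,\CC)$-valued function holomorphic near $\mathbb A$, and put $P_J=JPJ^{-1}$. Then $R_J=P-P_J$ is an integral operator on $\gamma$ with the holomorphic kernel $(1-J(u)J(z)^{-1})/(2\pi i(z-u))$. Widom's constant is the Fredholm determinant
\begin{equation}\label{eq:Widom}
\Ww(J)=\det(1-PR_J)=\det(1-PR_JP),\qquad PR_JP=PJ(1-P)J^{-1}P.
\end{equation}
It is continuous under uniform convergence of $J$ near $\mathbb A$, and it equals $1$ if $J$ extends holomorphically inside $\gamma$. For an antiholomorphic $\wt J$, define $\wt\Ww(\wt J)$ by applying complex conjugation to both the argument and the value of $\Ww$.

\begin{lemma}\label{lem:glue}
Let $E^\alpha_\delta$ and $E^\beta_\delta$ be tame families, and put $J=\Psi_\alpha^{-1}\Psi_\beta$ and $\wt J=\wt\Psi_\alpha^{-1}\wt\Psi_\beta$ near $\mathbb A$. Then
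\begin{equation}\label{eq:glue}
\lim_{\delta\to0}\frac{F_\delta(E_\delta^{\alpha\beta})F_\delta(E_\delta^{\beta\alpha})}{F_\delta(E_\delta^\alpha)F_\delta(E_\delta^\beta)}=\Ww(J)\,\wt\Ww(\wt J).
\end{equation}
If this limit is nonzero, then $E_\delta^{\alpha\beta}$ and $E_\delta^{\beta\alpha}$ are tame. As the set $L$ one can take the union of the two given sets, the punctures and $\gamma$.
\end{lemma}

\begin{proof}
The factors $a_\delta$ cancel, so we must find the limit of \eqref{eq:exact}. Let $(b,w)$ be an edge crossing $\gamma$, and let $dz$ be the step of $\gamma$ across it. In a local flat frame,
\begin{equation}\label{eq:dz}
D(w,b)=i\,dz/\delta,\qquad\epsilon_b\epsilon_wD(w,b)=-i\,d\bar z/\delta.
\end{equation}
Each of $\epsilon_b$ and $\epsilon_w$ alternates along every side of $\gamma$. The same holds for $\gamma'$.

The trace of $(G_\alpha D'\Delta D)^k$ is a sum over $2k$ edges which cross $\gamma'$ and $\gamma$ in turn. Substitute \eqref{eq:asymp} and expand, choosing the holomorphic or the antiholomorphic part of each kernel. The errors contribute $o(1)$. If two consecutive choices differ, the edge between them carries a single alternating sign, multiplied by a piecewise continuous function, so the term tends to zero. The two remaining terms are Riemann sums, by \eqref{eq:dz}. In the holomorphic term, $G_\alpha D'$ becomes $\Psi_\alpha P\Psi_\alpha^{-1}$ and $\Delta D$ becomes $\Psi_\alpha R_J\Psi_\alpha^{-1}$. Hence the trace tends to $\Tr(PR_J)^k$ plus its antiholomorphic counterpart.

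The determinant in \eqref{eq:exact} is that of $1-B$, where $B$ is indexed by the $O(\delta^{-1})$ edges crossing $\gamma$ and has entries $O(\delta)$. By Hadamard's inequality, the $k$-th term of its Fredholm expansion is at most $C^kk^{k/2}/k!$. Each term is a polynomial in the traces just computed. This proves \eqref{eq:glue}.

By Lemma~\ref{lem:tame}, the asymptotics of $\Delta$ is valid also near the diagonal of $\gamma\times\gamma$. The same argument then shows that $\det(1+\Delta D)$ tends to $\det(1+R_J)$ times its antiholomorphic counterpart.

Suppose now that the limit \eqref{eq:glue} is nonzero. Its left-hand side is symmetric in $\alpha$ and $\beta$, so both $\Ww(J)$ and $\Ww(J^{-1})$ are nonzero. Hence $PJPJ^{-1}$ and $PJ^{-1}PJ$ are injective on the range of $P$. Let $(1+P-P_J)f=0$. Applying $P_J$ gives $P_JPf=0$, and so $Pf=0$. Then $f=P_Jf=Jh$ with $h$ in the range of $P$ and $PJh=0$, which forces $h=0$. Thus $\det(1+R_J)\ne0$, and likewise in the antiholomorphic case.

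It follows that $\det(1+\Delta D)$ stays away from zero. By the Fredholm expansion of the minors and Hadamard's inequality, the entries of $(1+\Delta D)^{-1}-1$ along $\gamma$ are $O(\delta)$. In particular, $(1+\Delta D)^{-1}$ is bounded there in the supremum norm. Lemma~\ref{lem:exact} and the uniqueness of the decaying inverse give
\[
G_{\alpha\beta}=\Pi-\Pi D(1+\Delta D)^{-1}\Delta.
\]
Take $L$ as in the statement. The kernel $\Pi$ satisfies \eqref{eq:tame}. For vertices $b',w'$ adjacent to $\gamma$, Lemma~\ref{lem:tame}(1) gives
\[
\sum_{w'}|\Pi(b,w')|\lesssim\omega_L(b),\qquad\max_{b'}|\Delta(b',w)|\lesssim\delta\,\omega_L(w).
\]
In the first bound we used that $\sum_{w'}\delta/|b-w'|$ grows only logarithmically near $\gamma$. In the second we used that the singular parts of $G_\alpha$ and $G_\beta$ cancel near $\mathbb A$. Hence $G_{\alpha\beta}$ satisfies \eqref{eq:tame}, and by symmetry so does $G_{\beta\alpha}$.
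\end{proof}

\subsection{Convergence for any number of punctures}
Let $\Aa$ be the set of admissible matrices. It is connected, since $e^{2\pi is\Theta}$, $s\in[0,1]$, is a path in $\Aa$. Admissible representations are parametrized by
\[
\Rr_n=\{(M_1,\dots,M_n)\in\Aa^n:\ M_1\cdots M_n=1\},
\]
which we view as an open subset of $\SL(2,\CC)^{n-1}$. Note that $a_\delta(\theta)$ is even and does not vanish in the strip, so it is a nonvanishing holomorphic function on $\Aa$.

\begin{lemma}\label{lem:connected}
The manifold $\Rr_n$ is connected.
\end{lemma}

\begin{proof}
We have $\Rr_2\simeq\Aa$. Let $n\ge3$. After a small perturbation, $M=M_1M_2$ has non-real trace. Then $M\in\Aa$, and in a suitable basis $M=\diag(\lambda,\lambda^{-1})$ with $\lambda^2\ne1$.

Vary $M_1=(m_{ij})$, keeping $M,M_3,\dots,M_n$ fixed. The traces $\Tr M_1=m_{11}+m_{22}$ and $\Tr M_2=\lambda^{-1}m_{11}+\lambda m_{22}$ are linear coordinates on the diagonal entries, and each ranges over the connected set $\CC\smallsetminus(-\infty,-2]$. The fibers $\{m_{12}m_{21}=m_{11}m_{22}-1\}$ are connected, and $m_{12}=1$ defines a continuous section. So we can move $M_1$ to the identity within $\Rr_n$, and conclude by induction.
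\end{proof}

\begin{prop}\label{prop:exist}
The functions $F_\delta$ converge locally uniformly to a function $F$ which is continuous in $(\bx,\rho)$ and holomorphic in $\rho$. Every family whose limit satisfies $F\ne0$ is tame. On the set $\{F\ne0\}$, the frames $\Psi$ and $\wt\Psi$ exist and, when normalized at a point, depend continuously on $(\bx,\rho)$.
\end{prop}

\begin{proof}
Fix a sequence $\delta\to0$ and face centers $\bx_\delta\to\bx$. We consider families $E_\delta(m)$ whose transition matrices are holomorphic functions of a point $m$ of a connected complex manifold $\Mm$, and are trivial at some $m_0$. Then $F_\delta(m)$ and $F_\delta(m)G_{E_\delta(m)}(b,w)$ are holomorphic on $\Mm$, and $F_\delta(m_0)=1$.

Call $E_\delta(\cdot)$ \emph{good} if $F_\delta$ converges locally uniformly on $\Mm$, and $F_\delta G_{E_\delta}$ satisfies the bound \eqref{eq:tame} locally uniformly, with $L_\delta$ independent of $m$. In that case $E_\delta(m_\delta)$ is tame whenever $m_\delta\to m$ and $F(m)\ne0$.

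We use the following form of the maximum principle. If $f\not\equiv0$ is holomorphic on $\Mm$, then locally uniform bounds, and locally uniform convergence, of holomorphic functions on $\Mm$ extend from $\{f\ne0\}$ to $\Mm$. Indeed, each point is the center of a small analytic disc whose boundary avoids $\{f=0\}$, and the same is true of nearby translates of this disc.

\emph{Step 1: exchanges of good families.} Let $E^\alpha$ and $E^\beta$ be good, with an identification near $\mathbb A$ which is holomorphic in $m$. Lemma~\ref{lem:glue} applies along all sequences $m_\delta\to m$ with $F^\alpha(m)F^\beta(m)\ne0$. So $F^{\alpha\beta}_\delta F^{\beta\alpha}_\delta$ converges locally uniformly on this set, and hence on $\Mm$. Suppose that each of the two factors converges locally uniformly. Then Lemma~\ref{lem:glue} gives \eqref{eq:tame} locally uniformly on $\{F^\alpha F^\beta F^{\alpha\beta}F^{\beta\alpha}\ne0\}$. By the maximum principle, $E^{\alpha\beta}$ and $E^{\beta\alpha}$ are good.

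\emph{Step 2: the doubled configuration.} Choose diagonal lines $\Lambda_\delta\to\Lambda$ through vertices of the lattice, with all $x_j$ strictly on one side of $\Lambda$. Join the punctures to $\Lambda_\delta$ by disjoint polygonal arcs, and extend each arc by its reflection in $\Lambda_\delta$. Each doubled arc joins two face centers on a common diagonal.

For $(M_1,\dots,M_n)\in\Aa^n$, let $B_k$ be the bundle with transition matrices $M_1,\dots,M_k$ across the first $k$ doubled arcs. The trivial bundle $B_0$ is good. Suppose that $E^\beta=B_{k-1}$ is good. Let $E^\alpha$ be the bundle with the $k$-th arc alone, which is good by Lemma~\ref{lem:dipole}. Let $\mathbb A$ closely surround this arc. Then $E^{\alpha\beta}=B_k$ and $E^{\beta\alpha}$ is trivial. By Step~1, $B_k$ is good. Hence $B_n$ is good.

\emph{Step 3: removing the mirror image.} Number the arcs so that the holonomy around all of $x_1,\dots,x_n$ is $M_1\cdots M_n$, and restrict to $\Mm=\Rr_n$. This manifold is connected by Lemma~\ref{lem:connected}. Let $\mathbb A$ surround $x_1,\dots,x_n$ without meeting $\Lambda$. The bundle $E^\alpha=B_n$ is trivial near $\mathbb A$, so we can take $E^\beta$ to be the trivial bundle.

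Then $E^{\alpha\beta}$ is the general admissible bundle with punctures $\bx_\delta$, and $E^{\beta\alpha}$ is its mirror image. The reflection preserves the double-dimer measure, so $F^{\beta\alpha}_\delta=F^{\alpha\beta}_\delta$. By Step~1, $(F^{\alpha\beta}_\delta)^2$ converges locally uniformly on $\Rr_n$. The functions $F_\delta^{\alpha\beta}$ thus form a normal family whose limit points agree up to a global sign. Since they equal $1$ at the trivial representation, they converge. By Step~1 again, $E^{\alpha\beta}$ is good.

The sequences $\delta\to0$ and $\bx_\delta\to\bx$ were arbitrary. Hence the limit does not depend on them, it is continuous, and the convergence is locally uniform in $\bx$. In the same way, \eqref{eq:asymp} holds along all families converging to a point of $\{F\ne0\}$, which gives the continuity of the frames.
\end{proof}

\section{Tau functions and the structure constant}\label{sec:tau}

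\subsection{Moving a puncture}
Write $A=\Psi^{-1}\Psi'$. The quantity $H_j$ in \eqref{eq:JMU} is the residue of $\frac12\Tr A^2$ at $x_j$. Computing this residue from \eqref{eq:frame} gives
\begin{equation}\label{eq:H}
H_j=\Tr\big(\Theta_j\Phi_j'(x_j)\Phi_j(x_j)^{-1}\big).
\end{equation}
The same holds for $\wt H_j$, with $-\Theta_j$ in place of $\Theta_j$ and with the derivative in $\bar z$.

\begin{prop}\label{prop:JMU}
The equations \eqref{eq:JMU} hold on $\{F\ne0\}$, and $F$ is M\"obius covariant.
\end{prop}

\begin{proof}
Fix $j$, and write $x=x_j$, $\Theta=\Theta_j$, $\theta=\theta_j$. Let $\mathbb A$ be a small annulus around $x$. Choose one of the two diagonal lines through $x$, a point $y$ on it outside $\gamma'$, and a point $x+t$ on it close to $x$.

Take $E^\alpha=E$, and let $E^\beta$ have punctures $x+t$ and $y$, with the same holonomy along $\gamma$. Then $E^{\alpha\beta}$ has punctures $x$ and $y$, and $E^{\beta\alpha}$ is the bundle $E_t$ obtained from $E$ by moving $x$ to $x+t$. Lemmas~\ref{lem:dipole} and~\ref{lem:glue} give
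\begin{equation}\label{eq:move}
\frac{F(E_t)}{F(E)}=\Big|\frac{x+t-y}{x-y}\Big|^{-4\theta^2}\Ww(J_t)\,\wt\Ww(\wt J_t).
\end{equation}
Here $\Psi_\beta=\big(\frac{z-x-t}{z-y}\big)^\Theta$. With $\Phi=(z-y)^\Theta\Phi_j$, which is holomorphic inside $\gamma'$, we have
\[
J_t=\Phi^{-1}\Big(1-\frac t{z-x}\Big)^{\Theta}.
\]
For $f$ in the range of $P$, we get $(1-P)J_t^{-1}f=t\,\Theta\Phi(x)f(x)/(z-x)+O(t^2)$, and therefore
\[
(PR_{J_t}Pf)(z)=t\,\frac{\Phi(z)^{-1}-\Phi(x)^{-1}}{z-x}\,\Theta\Phi(x)f(x)+O(t^2).
\]
The kernel of this operator is holomorphic in $t$. Taking the trace and using \eqref{eq:Widom} and \eqref{eq:H}, we obtain
\[
\log\Ww(J_t)=t\Tr\big(\Theta\Phi'(x)\Phi(x)^{-1}\big)+O(t^2)=t\Big(H_j+\frac{2\theta^2}{x-y}\Big)+O(t^2).
\]
The antiholomorphic factor is similar. The terms containing $y$ cancel in \eqref{eq:move}, leaving
\[
\log\big(F(E_t)/F(E)\big)=tH_j+\bar t\wt H_j+O(|t|^2).
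\]
This holds in both diagonal directions, and $H_j,\wt H_j$ are continuous by Proposition~\ref{prop:exist}. So $F$ is continuously differentiable on $\{F\neq0\}$ and satisfies \eqref{eq:JMU}.

We have $\frac12\Tr A^2=\sum_j\big(\theta_j^2(z-x_j)^{-2}+H_j(z-x_j)^{-1}\big)$, and this is $O(z^{-4})$ at infinity. Hence $\sum_j\big(v(x_j)H_j+\theta_j^2v'(x_j)\big)=0$ for every quadratic polynomial $v$, and similarly for $\wt H_j$. Consider $F(\phi(\bx);\phi_*\rho)\prod_j|\phi'(x_j)|^{2\theta_j^2}$ on the connected set of M\"obius maps which keep all $x_j$ finite. This function is continuous, and it is locally constant where it is nonzero. So it is constant.
\end{proof}

By covariance, the two-point function is $|x-y|^{-4\theta^2}$ for all $x\ne y$. On a sphere with three punctures, a simple loop is either contractible or separates one puncture from the others. So for $n=3$ we have
\begin{equation}\label{eq:three}
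Z_\delta=\EE\prod_{j=1}^3(\cos2\pi\theta_j)^{N_{\delta,j}}.
\end{equation}
Every triple of parameters occurs, in a holomorphic way: take
\[
M_1=\begin{pmatrix}e^{2\pi i\theta_1}&1\\0&e^{-2\pi i\theta_1}\end{pmatrix},\qquad
M_2=\begin{pmatrix}e^{2\pi i\theta_2}&0\\2\cos2\pi\theta_3-2\cos2\pi(\theta_1+\theta_2)&e^{-2\pi i\theta_2}\end{pmatrix}.
\]
Covariance now gives
\begin{equation}\label{eq:c}
F=c(\theta_1,\theta_2,\theta_3)\prod_{i<j}|x_i-x_j|^{2(\theta_k^2-\theta_i^2-\theta_j^2)},
\end{equation}
where $c$ is symmetric and holomorphic in the product of the strips. Since $N_{\delta,1}+N_{\delta,3}$ counts the loops separating $x_1$ from $x_3$, the triple $(\theta,0,\theta)$ gives the two-point function. Thus
\begin{equation}\label{eq:cnorm}
c(\theta,0,\theta)=1,\qquad(\partial_3c)(\theta,0,\theta)=0,
\end{equation}
where the second identity follows by differentiating the first and using symmetry.

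\subsection{Merging two punctures}

\begin{prop}\label{prop:fusion}
Part (3) of Theorem~\ref{thm:2} holds with $c$ in place of $\sC$, locally uniformly in the representations satisfying its hypotheses.
\end{prop}

\begin{proof}
Let $E_t$ be the bundle with $x_2=x_1+t$. Let $\mathbb A$ be a small fixed annulus around $x_1$, and let $y$ be a point outside $\gamma'$. Take $E^\alpha=E'$. Let $E^\beta$ agree with $E_t$ inside $\gamma'$ and have the single further puncture $y$. Then $E^{\beta\alpha}=E_t$, and $E^{\alpha\beta}$ has punctures $x_1$ and $y$. By \eqref{eq:c},
\[
F(E^\beta)/F(E^{\alpha\beta})\sim c(\theta_1,\theta_2,\sigma)|t|^{2(\sigma^2-\theta_1^2-\theta_2^2)}.
\]
Both $F(E^\alpha)$ and $F(E^\beta)$ are nonzero, so Lemma~\ref{lem:glue} applies. It remains to show that the Widom constants tend to $1$.

Put $\zeta(z)=(z-x_1)/(z-y)$ and $k=1/\zeta(x_2)$, so that $k\to\infty$ with a convergent argument. The map $k\zeta$ identifies $E^\beta$ with a bundle punctured at $0,1,\infty$ which does not depend on $t$. Near infinity, the Fuchsian frame of the latter can be written as $u^\Theta\Phi(1/u)$, where $\Phi(0)=1$ and $\Theta$ is the exponent of $E'$ at $x_1$. So near $\mathbb A$ we may take
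\[
\Psi_\beta=\zeta^\Theta\,k^\Theta\Phi\big(1/(k\zeta)\big)k^{-\Theta}=\zeta^\Theta\big(1+O(|k|^{2|\Re\sigma|-1}\log^2|k|)\big).
\]
Thus $J$ tends to $\Psi_\alpha^{-1}\zeta^\Theta$, which extends holomorphically inside $\gamma$, and $\Ww(J)\to1$. The same applies to $\wt J$. All the estimates are locally uniform in $\rho$, by the continuity of the frames.
\end{proof}

\subsection{A hypergeometric integral}
For $s$ near $1$, define
\[
q_\pm(s)=\frac{\Gamma(1+2sp)\,\Gamma(1\mp2s\theta_1)}{\Gamma(1+s(p\mp\theta_1+\theta_3))\,\Gamma(1+s(p\mp\theta_1-\theta_3))},\qquad
\lambda(p)=\frac d{ds}\log\frac{q_+(s)}{q_-(s)}\Big|_{s=1}.
\]

\begin{lemma}\label{lem:hyper}
Let $p$ be real and $\theta_1,|p|,\theta_3\in(0,\frac14)$. Let $A_1$, $A_2$ and $A_1+A_2$ be $2\times2$ matrices with eigenvalues $\pm\theta_1$, $\pm p$ and $\pm\theta_3$. Let a row vector $y(t)$ solve
\[
y'=yA,\qquad A=\frac{A_1}t+\frac{A_2}{t-1},\qquad 0<t<1,
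\]
with $(1-t)^{-p}y$ holomorphic at $1$. Then $t\det(y,y')$ has a limit $2\theta_1\mu$ as $t\to0$, and
\[
\int_t^1\det(y,y')=-\mu\big(2\theta_1\log t+\lambda(p)\big)+o(1).
\]
\end{lemma}

\begin{proof}
Write $\theta=\theta_1$. After a unimodular change of basis, $A_1=\diag(\theta,-\theta)$. Let $(v_1,v_2)$ be the value of $(1-t)^{-p}y$ at $1$. Eliminating the first component of $y=(y_1,y_2)$ gives
\[
(t-1)y_2''+y_2'+\Big(\frac{\theta(1+\theta)}{t^2}+\frac{p^2-\theta_3^2}t-\frac{p^2}{t-1}\Big)y_2=0.
\]
This is Riemann's equation, with exponents $-\theta,1+\theta$ at $0$, $\pm p$ at $1$ and $\pm\theta_3$ at infinity. Hence
\[
y_2=v_2\,t^{-\theta}(1-t)^p\,{}_2F_1(p-\theta+\theta_3,\,p-\theta-\theta_3;\,1+2p;\,1-t).
\]
The same formula with $v_1$ and $-\theta$ in place of $v_2$ and $\theta$ gives $y_1$.

Multiplying $\theta$, $p$ and $\theta_3$ by $s$ in these formulas, we get the solution $y^{(s)}$ of $y'=s\,yA$ with the same leading vector $(v_1,v_2)$ at $1$. By Gauss's evaluation of ${}_2F_1$ at $1$, its expansion at $0$ is
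\begin{equation}\label{eq:ys}
y^{(s)}=v_1q_+(s)\,t^{s\theta}\big((1,0)+O(t)\big)+v_2q_-(s)\,t^{-s\theta}\big((0,1)+O(t)\big),
\end{equation}
with error terms holomorphic in $s$. In particular, $\mu=-v_1v_2q_+(1)q_-(1)$.

Let $\dot y$ be the derivative of $y^{(s)}$ at $s=1$. Then $\dot y'=\dot yA+yA$. Since $\Tr A=0$,
\[
\frac d{dt}\det(y,\dot y)=\det(y,yA)=\det(y,y').
\]
As $t\to1$, we have $\det(y,\dot y)=O((1-t)^{1+2p})\to0$, because the leading vector does not depend on $s$. As $t\to0$, \eqref{eq:ys} gives $\det(y,\dot y)=\mu(2\theta\log t+\lambda(p))+o(1)$. The lemma follows.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:1} and~\ref{thm:2}}
In view of \eqref{eq:three}, \eqref{eq:c} and Propositions~\ref{prop:exist}, \ref{prop:JMU} and~\ref{prop:fusion}, it only remains to prove that $c=\sC$.

By covariance we may place one puncture $x_n$ at infinity, defining $F$ as the limit of $|x_n|^{4\theta_n^2}F$. The equations \eqref{eq:JMU} and \eqref{eq:H} and Proposition~\ref{prop:fusion} keep their form for the finite punctures. The three-point function at $0,1,\infty$ is then $c$.

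Since $c(0,0,0)=1$, the function $c$ is nonzero near the origin. Fix small positive $\theta_1,\theta_2,\theta_3$ with $\theta_3\ne|\theta_1\pm\theta_2|$, and a bundle $E$ with these parameters at $0,1,\infty$. Use as cuts the vertical rays going up from $0$ and $1$, and choose the flat frame so that $\Theta_2=\diag(\theta_2,-\theta_2)$. Put
\[
X=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad\kappa=\frac{\Tr(\Theta_1X)}{2\theta_1}=\frac{(\Theta_1)_{12}}{2\theta_1}.
\]
Then $\kappa\ne0$. Otherwise both monodromy matrices would be lower triangular, and this would force $\theta_3=|\theta_1\pm\theta_2|$.

For $t\in(0,1)$ and small $\eps\in\CC$, add to $E$ a puncture at $t$ with exponent $\eps X$, with its cut going up from $t$. Call the result $E_{\eps,t}$. Its parameter at $t$ is $0$, and its parameter $\theta_3(\eps)$ at infinity does not depend on $t$. We have $F(E_{0,t})=c(\theta_1,\theta_2,\theta_3)\ne0$. Set
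\[
f(t)=\frac{\partial}{\partial\eps}\log F(E_{\eps,t})\Big|_{\eps=0}.
\]
We compute the change of $f$ along $(0,1)$ in two ways.

\emph{The endpoints.} Recall that $e^{2\pi i\Theta_j}=\cos2\pi\theta_j+i\theta_j^{-1}\sin(2\pi\theta_j)\Theta_j$. When $t$ merges with $0$, the merged parameter $\sigma(\eps)$ is given by $2\cos2\pi\sigma=\Tr\big(e^{2\pi i\Theta_1}(1+2\pi i\eps X)\big)$. Thus $\sigma(0)=\theta_1$ and $\sigma'(0)=\kappa$. When $t$ merges with $1$, the merged parameter is exactly $\theta_2$, since $\Tr(\Theta_2X)=0$. Proposition~\ref{prop:fusion} and \eqref{eq:cnorm} give
\begin{align*}
F(E_{\eps,t})&\sim t^{2(\sigma^2-\theta_1^2)}\,c(\theta_1,0,\sigma)\,c(\sigma,\theta_2,\theta_3(\eps))&&\text{as }t\to0,\\
F(E_{\eps,t})&\to c(\theta_1,\theta_2,\theta_3(\eps))&&\text{as }t\to1.
\end{align*}
These relations are uniform in small $\eps$, so we may differentiate their logarithms. The terms with $\theta_3'(0)$ cancel in the difference, and by \eqref{eq:cnorm} we get
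\begin{equation}\label{eq:ends}
f(t)-f(1-)=\kappa\big(4\theta_1\log t+\partial_1\log c(\theta_1,\theta_2,\theta_3)\big)+o(1),\qquad t\to0.
\end{equation}

\emph{The derivative.} Apply \eqref{eq:JMU} and \eqref{eq:H} to the puncture $t$. As $\eps\to0$, the regular factors of the two frames at $t$ tend to the frames $\Psi$ and $\wt\Psi$ of $E$, locally uniformly in $t$. With primes denoting derivatives along the real axis, we obtain
\[
f'(t)=\Tr(X\Psi'\Psi^{-1})-\Tr(X\wt\Psi'\wt\Psi^{-1})=\det(y,y')-\det(\wt y,\wt y\,'),
\]
where $y$ and $\wt y$ are the first rows of $\Psi$ and $\wt\Psi$.

Both rows satisfy the hypotheses of Lemma~\ref{lem:hyper}, with $p=\theta_2$ for $y$ and $p=-\theta_2$ for $\wt y$. As $t\to0$, we have $t\Psi'\Psi^{-1}\to\Theta_1$ and $t\wt\Psi'\wt\Psi^{-1}\to-\Theta_1$. So $\mu=\kappa$ for $y$ and $\mu=-\kappa$ for $\wt y$. Therefore
\[
f(t)-f(1-)=-\int_t^1f'=\kappa\big(4\theta_1\log t+\lambda(\theta_2)+\lambda(-\theta_2)\big)+o(1).
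\]

\emph{Conclusion.} Let $\psi=\Gamma'/\Gamma$ and $h(u)=u(\psi(1+u)+\psi(1-u))$. Comparing with \eqref{eq:ends} and collecting the Gamma functions, we find
\[
\partial_1\log c=\lambda(\theta_2)+\lambda(-\theta_2)=\sum_{\pm,\pm}h(\theta_1\pm\theta_2\pm\theta_3)-2h(2\theta_1).
\]
The Barnes function satisfies $\frac d{du}\log\sG(1+u)=\frac12\log2\pi-\frac12-u+u\psi(1+u)$, so that $(\log g)'(u)=h(u)-2u$. The linear terms cancel in the logarithmic derivative of \eqref{eq:DOZZ}. Hence $\partial_1\log c=\partial_1\log\sC$ on an open set of real triples, and by analyticity near the origin. Both functions are symmetric and equal $1$ at the origin. So $c=\sC$ near the origin, and hence in the whole product of strips. \qed

\begin{cor}\label{cor:prob}
Let $p_\delta(x_1,\dots,x_n)$ be the probability that no double-dimer loop separates any two of the points $x_1,\dots,x_n$. For distinct $x_1,x_2,x_3$, as $\delta\to0$,
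\begin{gather*}
p_\delta(x_1,x_2)\sim g(\tfrac14)^4\Big(\frac{\delta}{\sqrt2\,|x_1-x_2|}\Big)^{1/4},\qquad
\frac{p_\delta(x_1,x_2,x_3)}{\sqrt{p_\delta(x_1,x_2)\,p_\delta(x_2,x_3)\,p_\delta(x_1,x_3)}}\to2^{-1/4},\\
\Cov(N_{\delta,1},N_{\delta,2})\to-\frac{3\zeta(3)}{\pi^4}.
\end{gather*}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:1} to the triples $(\frac14,\frac14,0)$ and $(\frac14,\frac14,\frac14)$. This gives the first claim and shows that the ratio tends to
\[
\frac{g(\frac34)\,g(\frac14)^3}{g(\frac12)^3}=\frac{\Gamma(\frac34)\,\Gamma(\frac14)^3\,\sG(\frac14)^4\,\sG(\frac34)^4}{\pi^{3/2}\,\sG(\frac12)^6}.
\]
This equals $2^{-1/4}$, by the classical values $\sG(\frac14)\sG(\frac34)=e^{3/16}\mathsf A^{-9/4}\Gamma(\frac14)^{-3/4}\Gamma(\frac34)^{-1/4}$ and $\sG(\frac12)=2^{1/24}e^{1/8}\pi^{-1/4}\mathsf A^{-3/2}$, where $\mathsf A$ is Glaisher's constant.

For the covariance, put $e^{s_j}=\cos2\pi\theta_j$, so that $\theta_j^2=-s_j/(2\pi^2)+O(s_j^2)$. By Theorem~\ref{thm:1}, uniformly for complex $s_j$ near $0$, the function $\log\EE\exp(\sum_js_jN_{\delta,j})$ equals $\log\sC+o(1)$ plus a sum of functions of one variable each. The coefficient of $u^4$ in $\log g(u)$ is $-\zeta(3)/2$. So the coefficient of $\theta_1^2\theta_2^2$ in $\log\sC$ is $-12\zeta(3)$, and that of $s_1s_2$ is $-3\zeta(3)/\pi^4$.
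\end{proof}

\end{document}
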